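\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\bbR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\bX}{{\partial X}}
\newcommand{\Xo}{X^\circ}
\newcommand{\cinf}{C^\infty}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\calN}{\mathcal N}
\newcommand{\calU}{\mathcal U}
\newcommand{\calB}{\mathcal B}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title[Thresholds and late-time tails]{Thresholds and late-time tails
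for conformally compact metrics with variable curvature at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact connected manifold with boundary, of dimension
$n+1\ge2$, and fix a defining function $x$ for $\bX$. Every smooth metric
$\bar g$ on $X$ determines a complete metric
$$
g=\bar g/x^2
$$
on the interior $\Xo$. These are the \textit{conformally compact} metrics.
At $y\in\bX$ the sectional curvatures of $g$ have the limit $-\alpha(y)^2$,
where $\alpha$ is the boundary value of $|dx|_{\bar g}$. We write $h$ for
the metric induced by $\bar g$ on $\bX$, $\Delta\ge0$ for the Laplacian of
$g$ on functions, and $R(\lambda)=(\Delta-\lambda)^{-1}$. Set
$$
q=\frac{n^2\alpha^2}4,\qquad \alpha_0=\min\alpha,\qquad \lambda_0=\min q.
$$
Sets of metrics carry the $\cinf$ topology on $\bar g$.

\begin{theorem}\label{mazzeo}\cite{Ma88,Ma91}
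The essential spectrum of $\Delta$ is $[\lambda_0,\infty)$. It contains no
eigenvalue, with the possible exception of $\lambda_0$.
\end{theorem}

When $\alpha$ is constant, the resolvent is a meromorphic function of
$\sqrt{\lambda_0-\lambda}$ near the spectrum \cite{MM}, and the exceptional
eigenvalue never occurs \cite{Bou}. The single branch point is responsible
for the familiar $t^{-3/2}$ decay of waves and heat on hyperbolic space.

When $\alpha$ varies, each boundary point has its own threshold $q(y)$.
These thresholds fill out the set $q(\bX)$, which Borthwick called the
\textit{irregular} continuous spectrum. Among his results is the following.

\begin{theorem}\label{borth}\cite{Bo}
The resolvent continues meromorphically across $(\max q,\infty)$. The limit
$R(\lambda+i0)$ exists for each $\lambda>\lambda_0$.
\end{theorem}

These theorems leave three questions open. How do waves behave at late
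times? Is the irregular spectrum a true barrier to continuation? Does the
exceptional eigenvalue occur? We answer all three. Some statements assume
that $g$ is \textit{nonresonant}, meaning that $\lambda_0$ carries no
outgoing solution (Definition \ref{nonres}). We show that this condition is
open and dense. The results are as follows.
\begin{enumerate}
\item For any nonresonant metric, with no hypothesis on $\alpha$, the
late-time behavior of the wave and Schr\"odinger groups at bounded energies
is given by one oscillatory integral over $\bX$ (Theorem \ref{tails}). If
moreover $g$ is non-trapping and $\alpha$ is a Morse function, then the
solution of $(\del_t^2+\Delta)u=0$ with real data $(0,f)$,
$f\in\cinf_c(\Xo)$, is a finite sum of bound states plus
$$
t^{-\frac{n+3}2}\sum_{d\alpha(y)=0}
\re\Bigl[C_y\,e^{-in\alpha(y)t/2}\,P_y(z)\int P_yf\,dg\Bigr]
+O\bigl(t^{-\frac{n+3}2-\frac1{12}}\bigr).
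$$
Here $P_y$ is the Poisson kernel with pole $y$ at the energy $q(y)$, and
$C_y\ne0$ is explicit (Corollary \ref{morse}). The rate is sharp. Thus the
late-time frequencies are the critical values of $n\alpha/2$.

\item For every metric, $R(\lambda+i0)$ is smooth in $\lambda>\lambda_0$
away from the critical values of $q$. For real-analytic metrics it continues
holomorphically through all regular values (Theorem \ref{analytic}). For a
residual set of smooth metrics it continues through no point of $q(\bX)$
(Theorem \ref{natural}). The irregular spectrum is therefore generically a
natural boundary.

\item The exceptional eigenvalue of Theorem \ref{mazzeo} occurs in every
dimension. Whenever $\int_\bX(\alpha-\alpha_0)^{-1/2}dh<\infty$, it can be
produced by a conformal change of $g$ inside any given ball
(Theorem \ref{threshold}). For $n\ge2$ this covers the generic $\alpha$.

\item For nonresonant metrics without eigenvalues we find the large-time
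asymptotics of the heat kernel (Theorem \ref{heat}). It follows that Davies'
ratio limit conjecture \cite{Da} fails for arbitrarily small conformal
perturbations of hyperbolic space (Corollary \ref{davies}).
\end{enumerate}
We do not compute the contribution of $\lambda_0$ to the tails for resonant
metrics, and we do not study the further segments that \cite{Bo} excludes
on the non-physical sheet.

The first result has a simple physical reading. A wave with energy just
above $q(y)$ travels toward $y$ very slowly. Each direction thus leaves
behind a tail of size $t^{-3/2}$, oscillating at its own frequency. The
tails from neighboring directions cancel unless the frequency is stationary.

The proofs treat the indicial root as an independent variable in the Banach
space $C^{1/4}(\bX)$. The resolvent depends regularly on this variable, even
where the two indicial roots collide (\S\S\ref{outsec}--\ref{ressec}). A
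change of $\lambda$ moves the level set $\{q=\lambda\}$, and a flow on $X$
undoes this motion except near the critical points of $q$. There we flatten
$q$ by a small potential (\S\ref{regsec}), and we compute the effect of that
potential by Green's formula (\S\ref{tailsec}).

For variable $\alpha$, high-energy resolvent estimates were proved by
S\'a Barreto--Wang \cite{SW}, and an inverse problem was studied by Marazzi
\cite{Mar}. For constant $\alpha$, see \cite{AP,CH} for the $t^{-3/2}$ law.
The threshold eigenvalues found here resemble those of Schr\"odinger
operators in dimension $n+3$; the model for such analysis is Jensen--Kato
\cite{JK}. Critical values also act as thresholds for Euclidean potentials of
order zero \cite{HMV}. Davies' conjecture holds on universal covers of closed
negatively curved manifolds, by Ledrappier--Lim \cite{LL}. Kozma \cite{Ko}
disproved it for graphs, and the idea of letting two regions dominate in turn
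is his.

Several of our tools have well-known sources. Vasy \cite{Va} turned the
outgoing condition into a regularity condition by conjugating with a power
of $x$. The weighted H\"older spaces are those of \cite{Le}, and the scaling
argument in \S\ref{fredsec} follows Simon \cite{Si}. The flows are a boundary
version of Hunziker's distortions \cite{Hu}. Generic obstructions of another
kind to continuation, for constant $\alpha$, were found by Guillarmou
\cite{Gu}.

\section{Outgoing functions}\label{outsec}

Fix a collar $[0,x_0)\times\bX$ with coordinates $(x,y)$, and write $\del$
for ordinary derivatives in these coordinates. Fix also an even function
$\chi\in\cinf_c((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The
pairing $(f,f')=\int ff'\,dg$ and the pointwise product $\pair{\cdot,\cdot}$
of 1-forms are complex bilinear. Throughout,
$$
\gamma=\tfrac14,\qquad\delta=\tfrac15 .
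$$

Let $\Lambda^k$ consist of the functions, or tensors, on $\Xo$ whose
$C^{k,1/2}$ norms on unit balls of $g$ are uniformly bounded. Near $\bX$
the derivatives involved are $x\del_x$ and $x\del_y$, so $\Lambda^k$ does
not depend on $\bar g$. For $0<s<1$ put
$$
\calH_s=\{v\in\Lambda^2:\ dv\in x^s\Lambda^1\}.
$$
This is a Banach algebra containing $\cinf(X)$. Its elements satisfy
$|\del v|\le Cx^{s-1}$, so $\calH_s\subset C^s(X)$, and the inclusion into
$C(X)$ is compact. Integration in $x$ shows that the closed subspace of
functions vanishing on $\bX$ is $x^s\Lambda^2$. Mollifying at scale $x$
gives a bounded real linear extension operator
$E:C^\gamma(\bX)\to\calH_\gamma$, whose values are smooth in $\Xo$.

For $\nu\in C^\gamma(\bX)$ we set
$$
\sigma=\frac n2+E\nu,\qquad \kappa=\alpha\nu,\qquad
\calO_\nu=x^\sigma\calH_\delta .
$$
The \textit{leading coefficient} of $u=x^\sigma v\in\calO_\nu$ is
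$a=v|_\bX$. If $e\in x^\gamma\Lambda^2$, then $x^{\pm e}$ lies in
$\calH_\delta$ and has boundary value $1$. Hence any other extension of $\nu$
in $\calH_\gamma$ gives the same space and the same coefficient. In
particular $\Phi^*\calO_\nu=\calO_{\Phi^*\nu}$ for every diffeomorphism
$\Phi$ of $X$ preserving $x$.

\begin{definition}
A triple $(g,W,\nu)$, with $W\in\calH_\gamma$ and $\nu\in C^\gamma(\bX)$, is
\textit{admissible} if $\re\nu\ge0$ and $\kappa^2=q+W$ on $\bX$. Its
operator is
$$
L=x^{-\sigma}(\Delta+W)x^\sigma .
$$
\end{definition}

The functions
$$
A=|dx/x|_g^2=|dx|^2_{\bar g},\qquad B=\Delta\log x=nA+x\Delta_{\bar g}x
$$
are smooth on $X$. By the \textit{data} of a triple we mean
$A,B,W,\sigma\in\calH_\gamma$, together with the coefficients of $\Delta$ in
$\Lambda^0$, taken with respect to $x\del_x,x\del_y$ near the boundary.

\begin{lemma}\label{depend}
For an admissible triple, $L:\calH_\delta\to x^\delta\Lambda^0$ is bounded.
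If the data depend on a parameter continuously, H\"older continuously or
smoothly, then so does $L$, with corresponding bounds.
\end{lemma}

\begin{proof}
A computation gives
\begin{equation}\label{Lform}
Lv=\Delta v-2\Bigl\langle\sigma\frac{dx}x+(\log x)\,d\sigma,\,dv\Bigr\rangle
+cv,
\end{equation}
where $c=c_0+c_1$ and
\begin{align*}
c_0&=B\sigma-A\sigma^2+W,\\
c_1&=(\log x)\Delta\sigma-2(1+\sigma\log x)\pair{d\sigma,dx/x}
-(\log x)^2\pair{d\sigma,d\sigma}.
\end{align*}
The boundary value of $c_0\in\calH_\gamma$ is $q-\kappa^2+W=0$, so $c_0$ lies
in the closed subspace $x^\gamma\Lambda^2$. Since
$d\sigma\in x^\gamma\Lambda^1$, we get $c\in x^{s}\Lambda^0$ for every
$s<\gamma$. The other terms of \eqref{Lform} involve $v$ only through $dv$.
This proves boundedness. Each term is a bounded multilinear expression in the
data, which gives the second claim.
\end{proof}

Let $N$ be the unit normal to the level sets of $x$, in the direction of
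increasing $x$. For $u\in\calO_\nu$ with leading coefficient $a$,
\begin{equation}\label{asym}
\begin{split}
u&=x^{n/2+\nu(y)}\bigl(a(y)+O(x^\delta)\bigr),\\
Nu&=x^{n/2+\nu(y)}\bigl((\tfrac{n\alpha}2+\kappa)a(y)+O(x^\delta)\bigr).
\end{split}
\end{equation}
The area element of $\{x=\epsilon\}$ is $(1+O(\epsilon))\epsilon^{-n}dh$, and
\begin{equation}\label{vol}
dg=(1+O(x))\frac{dx\,dh}{\alpha x^{n+1}} .
\end{equation}
Green's formula therefore takes the following form.

\begin{lemma}\label{green}
Let $u\in\calO_\nu$ and $u'\in\calO_{\nu'}$ have leading coefficients $a$ and
$a'$, where $\re\nu\ge0$ and $\re\nu'\ge0$. Then
$$
\int_{x\ge\epsilon}(u'\Delta u-u\Delta u')\,dg
=\int_\bX(\kappa-\kappa')\,\epsilon^{\nu+\nu'}aa'\,dh+O(\epsilon^\delta).
$$
\end{lemma}

\section{The Fredholm property}\label{fredsec}

We start with the model problem on a half-space. The value $\nu=0$, where
the indicial roots collide, needs no special treatment.

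\begin{lemma}\label{liouville}
Let $\nu$ be a constant with $\re\nu\ge0$. Suppose that $w$ is a $C^2$
function on $\{x>0\}\subset\bbR^{1+n}$ with $|\del w|\le Cx^{\delta-1}$ and
\begin{equation}\label{model}
(x\del_x)^2w+2\nu\,x\del_xw+x^2\sum_i\del_{y_i}^2w=0 .
\end{equation}
Then $w$ is constant.
\end{lemma}

\begin{proof}
The gradient bound gives $|w|\le C(1+x+|y|)^\delta$, so $w$ has a tempered
Fourier transform $\hat w(x,\eta)$ in $y$. For $\eta\ne0$ the transformed
equation has the independent solutions
$$
m_1=x^{-\nu}I_\nu(x|\eta|),\qquad m_2=x^{-\nu}K_\nu(x|\eta|).
$$
The Wronskians $J_i=x^{2\nu}(m_i\,x\del_x\hat w-\hat w\,x\del_xm_i)$ are
distributions on $\{\eta\ne0\}$ that do not depend on $x$. As $x\to\infty$,
$m_2$ decays exponentially with all its derivatives, so $J_2=0$. As $x\to0$,
$x^{2\nu}$ and $m_1$ are bounded, $x\del_xm_1=O(x^2)$ and
$x\del_x\hat w=O(x^\delta)$. These bounds on $m_1$ hold with all
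$\eta$-derivatives, so $J_1=0$.

Thus $\hat w$ is supported at $\eta=0$, and $w$ is a polynomial in $y$. Its
growth is sublinear, so it is independent of $y$. Now \eqref{model} gives
$x\del_xw=Cx^{-2\nu}$, which is $O(x^\delta)$ as $x\to0$ only if $C=0$.
\end{proof}

\begin{proposition}\label{fredholm}
For every admissible triple, $L:\calH_\delta\to x^\delta\Lambda^0$ is
Fredholm of index zero.
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{apriori}
\norm v_{\calH_\delta}\le C\bigl(\norm{Lv}_{x^\delta\Lambda^0}+\sup|v|\bigr).
\end{equation}
The operator $L-c$ annihilates constants. Applying the interior Schauder
estimate to $v-v(z)$, on a ball about each point $z$, proves \eqref{apriori}
with the extra term $C\sup x^{-\delta}|dv|$ on the right.

Suppose \eqref{apriori} fails. Then there are $v_j$ of norm $1$ with
$Lv_j\to0$ and $\sup|v_j|\to0$, and points $z_j$ at which
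$x^{-\delta}|dv_j|$ is bounded below. By interpolation $dv_j\to0$ on compact
subsets of $\Xo$. So we may assume that $z_j=(x_j,y_j)\to(0,y_\infty)$. In a
boundary chart put
$$
w_j(x,y)=x_j^{-\delta}\bigl(v_j(x_jx,\,y_j+x_jy)-v_j(z_j)\bigr).
$$
A subsequence converges in $C^2_{\rm loc}$ on the half-space to a nonconstant
$w$ with $|\del w|\le Cx^{\delta-1}$. The term $cv_j$ disappears in the
limit, because $c=o(x^\delta)$. The metric converges to
$\bar g(0,y_\infty)/x^2$, and a linear change of variables preserving $x$
turns this into $(dx^2+dy^2)/(\alpha(y_\infty)x)^2$. By \eqref{Lform}, $w$
then solves \eqref{model} with $\nu=\nu(y_\infty)$. This contradicts
Lemma \ref{liouville} and proves \eqref{apriori}.

Hence $L$ has finite-dimensional kernel and closed range, and its index is
constant along paths of admissible triples. Any two triples are joined by
such a path: interpolate $\bar g$, $W$ and $\nu$ linearly, and add
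$E(\kappa^2-q-W|_\bX)$ to $W$. It remains to find one invertible $L$.

Take $\alpha\equiv1$, $W=n+1$ and $\nu=n/2+1$. Since $\calO_\nu\subset L^2$
and $\Delta\ge0$, the operator $L$ is injective. By Mazzeo--Melrose
\cite{MM}, $(\Delta+n+1)^{-1}$ maps $\cinf_c(\Xo)$ into
$x^{n+1}\cinf(X)\subset\calO_\nu$. So the range of $L$ contains
$\cinf_c(\Xo)$. Any $F\in x^\delta\Lambda^0$ is the locally uniform limit of
a sequence $F_j\in\cinf_c(\Xo)$ that is bounded in $x^\delta\Lambda^0$. The
solutions of $Lv_j=F_j$ are bounded in $\calH_\delta$, since $L$ is injective
with closed range. A subsequence converges, uniformly on $X$ and in
$C^2_{\rm loc}(\Xo)$, to some $v\in\calH_\delta$ with $Lv=F$.
\end{proof}

\section{The resolvent on the continuous spectrum}\label{ressec}

For $\im\lambda\ge0$ let
$$
\kappa(\lambda,y)=\sqrt{q(y)-\lambda},\qquad \re\kappa\ge0,\quad\im\kappa\le0.
$$
Write $L(\lambda)$ for the operator of the admissible triple
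$(g,-\lambda,\kappa/\alpha)$. The square root is H\"older of order $1/2$.
Thus $\kappa(\lambda,\cdot)$ is locally bounded in $C^{1/2}(\bX)$, and
interpolation with the sup norm gives
$$
\norm{\kappa(\lambda,\cdot)-\kappa(\lambda',\cdot)}_{C^\gamma}
\le C|\lambda-\lambda'|^{1/4}
$$
on bounded sets. By Lemma \ref{depend}, $L(\lambda)$ is locally H\"older of
order $1/4$ in $\lambda$. For the same reason it is jointly continuous in
$(\bar g,\lambda)$.

\begin{definition}\label{nonres}
The space of \textit{threshold states} is $\calN=x^\sigma\ker L(\lambda_0)$.
The metric is \textit{nonresonant} if $\calN=0$.
\end{definition}

We need Mazzeo's unique continuation theorem at infinity (\cite{Ma91}; see
also \cite[Proposition 6.4]{Bo}). It states that a solution of
$(\Delta-\lambda)u=0$ on $\Xo$, with $\lambda$ real, vanishes identically if
it is square integrable near some boundary point at which $q<\lambda$.

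\begin{proposition}\label{invert}
{\rm(i)} $L(\lambda)$ is invertible unless $\lambda$ is an eigenvalue below
$\lambda_0$, or $\lambda=\lambda_0$ and $\calN\ne0$.

{\rm(ii)} For real $\lambda\le\lambda_0$, the space $x^\sigma\ker L(\lambda)$
contains every $L^2$ solution of $(\Delta-\lambda)\psi=0$.
\end{proposition}

\begin{proof}
For (i) it suffices to check injectivity. If
$\lambda\notin[\lambda_0,\infty)$, then $\re\kappa>0$ and
$\calO_\nu\subset L^2$, so a null vector is an eigenfunction. Now let
$\lambda$ be real, $u\in\calO_\nu$ and $(\Delta-\lambda)u=f\in C_c(\Xo)$.
Lemma \ref{green} with $u'=\bar u$ gives
\begin{equation}\label{flux}
\im(u,\bar f)=\int_{q<\lambda}\sqrt{\lambda-q}\;|a|^2\,dh .
\end{equation}
If $f=0$ and $\lambda>\lambda_0$, then $a$ vanishes on the nonempty open set
$\{q<\lambda\}$. There $u=O(x^{n/2+\delta})$ by \eqref{asym}, so $u=0$ by
Mazzeo's theorem.

For (ii), let $\psi$ lie in $L^2$ or in $\calO_\nu$. Then
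$F\mapsto(\psi,x^\sigma F)$ is a bounded functional on $x^\delta\Lambda^0$,
and it determines $\psi$. We claim that it annihilates the range of
$L(\lambda)$ when $(\Delta-\lambda)\psi=0$. For $\psi\in\calO_\nu$ this is
Lemma \ref{green} with $\nu'=\nu$. For $\psi\in L^2$ and $u\in\calO_\nu$, put
$\chi_\epsilon=1-\chi(x/\epsilon)$. Then
$$
(\psi,\chi_\epsilon(\Delta-\lambda)u)=-(\psi,[\Delta,\chi_\epsilon]u)\to0,
$$
because $[\Delta,\chi_\epsilon]u$ is bounded in $L^2$ and supported in
$x\le2\epsilon$. This proves the claim. Since the index is zero,
$x^\sigma\ker L(\lambda)$ already accounts for the whole annihilator of the
range. Hence it contains $\psi$.
\end{proof}

In particular, a nonresonant metric has only finitely many eigenvalues, all
below $\lambda_0$. Wherever $L(\lambda)$ is invertible we put
$$
R(\lambda)f=x^\sigma L(\lambda)^{-1}(x^{-\sigma}f),\qquad f\in C^1_c(\Xo).
$$
Off the spectrum this is the resolvent. By continuity it equals
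$R(\lambda+i0)f$ on the real axis. Let $a_f(\lambda,\cdot)$ be its leading
coefficient. For $f$ supported in a fixed compact set, and locally uniformly
in $\lambda$,
\begin{equation}\label{holder}
|a_f(\lambda,y)-a_f(\lambda',y')|\le
C\bigl(|\lambda-\lambda'|^{1/4}+d(y,y')^{1/5}\bigr)\norm f_{C^1}.
\end{equation}
The \textit{Poisson kernel} is defined by
$$
a_f(\lambda,y)=\int P(\lambda,z,y)f(z)\,dg(z).
$$
Since $R(\lambda)(\Delta-\lambda)f=f$ for $f\in\cinf_c(\Xo)$, we have
$(\Delta_z-\lambda)P=0$. So $P$ is smooth in $z$, and by elliptic regularity
it inherits the H\"older continuity \eqref{holder}, with values in
$\cinf(\Xo)$. Stone's formula and \eqref{flux} show that the spectral measure
has the density
\begin{equation}\label{density}
e(\lambda,z,z')=\frac1\pi\int_{q<\lambda}\sqrt{\lambda-q}\;
P(\lambda,z,y)\overline{P(\lambda,z',y)}\,dh(y).
\end{equation}

\begin{lemma}\label{indep}
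If $L(\lambda)$ is invertible, the functions $P(\lambda,\cdot,y)$, $y\in\bX$,
are linearly independent on every nonempty open subset of $\Xo$.
\end{lemma}

\begin{proof}
Given $a\in\cinf(\bX)$, approximate $F=L(\lambda)Ea$ by $F_j\in\cinf_c(\Xo)$
as at the end of the proof of Proposition \ref{fredholm}. Then
$L(\lambda)^{-1}F_j\to Ea$ uniformly. So the functions $a_f(\lambda,\cdot)$
are dense in $C(\bX)$, which gives independence on $\Xo$. Interior unique
continuation does the rest.
\end{proof}

The next lemma measures the effect of a potential concentrated near the
boundary. Its point is that a potential of size $\tau$ can move $\kappa$ by
as much as $\sqrt\tau$.

\begin{lemma}\label{compare}
Let $\lambda$ be real and $L(\lambda)$ invertible. Let $V\in\cinf(X)$ have
boundary value $V_0$, and let $(g,V-\lambda,\nu')$ be an admissible triple
whose operator $L'$ is invertible. Define $R'$ and $a'_f$ from $L'$ as above.
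Suppose that $V$ is supported in $[0,2\rho]\times S$, that $\kappa'=\kappa$
outside $S$, and that
$$
|V|\le\tau,\qquad |V-V_0|\le\tau x/\rho
$$
in the collar. Then, with $|S|$ the volume of $S$,
$$
(R'f',f)-(R(\lambda)f,f')=
\int_S(\kappa-\kappa')\,\rho^{\nu+\nu'}a_f\,a'_{f'}\,dh+O(\tau|S|).
$$
The error is bounded by $C\tau|S|\,\norm f_{C^1}\norm{f'}_{C^1}$, where $C$
depends only on $g$, the supports of $f$ and $f'$, and bounds for $\nu,\nu'$
in $C^\gamma$ and for the two inverses.
\end{lemma}

\begin{proof}
Put $u=R(\lambda)f$ and $u'=R'f'$. By Lemma \ref{green} the left side equals
\begin{equation}\label{cmp}
-\int_{x\ge\epsilon}Vuu'\,dg+
\int_S(\kappa-\kappa')\epsilon^{\nu+\nu'}a_fa'_{f'}\,dh+O(\epsilon^\delta).
\end{equation}
By \eqref{asym} and \eqref{vol},
$$
uu'\,dg=x^{\nu+\nu'}\bigl(a_fa'_{f'}+O(x^\delta)\bigr)\frac{dx\,dh}{\alpha x}.
$$
With an error $O(\tau|S|)$ we may drop the term $O(x^\delta)$ and replace $V$
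by $V_0\mathbf 1_{x\le\rho}$. Since $V_0=\kappa'^2-\kappa^2$,
$$
\int_\epsilon^\rho V_0\,x^{\nu+\nu'}\frac{dx}{\alpha x}
=(\kappa'-\kappa)\bigl(\rho^{\nu+\nu'}-\epsilon^{\nu+\nu'}\bigr).
$$
The terms containing $\epsilon^{\nu+\nu'}$ in \eqref{cmp} now cancel, and we
let $\epsilon\to0$.
\end{proof}

Conformal changes reduce to potentials. For real $\beta\in\cinf(X)$,
\begin{equation}\label{conf}
\begin{split}
\Delta_{e^{2\beta}g}-\lambda&=
e^{-(n+3)\beta/2}\,(\Delta+V_\beta-\lambda)\,e^{(n-1)\beta/2},\\
V_\beta&=\lambda(1-e^{2\beta})-e^{-(n-1)\beta/2}\Delta e^{(n-1)\beta/2}.
\end{split}
\end{equation}

\section{The bottom of the continuous spectrum}\label{botsec}

\begin{theorem}\label{threshold}
{\rm(i)} The space $\calN$ is finite-dimensional. The eigenspace of $\Delta$
at $\lambda_0$ consists of those $u\in\calN$ whose leading coefficient
satisfies
$$
\int_\bX\frac{|a|^2}{\sqrt{\alpha-\alpha_0}}\,dh<\infty,
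$$
the integrand being taken as zero where $a=0$.

{\rm(ii)} The nonresonant metrics form an open dense set.

{\rm(iii)} Suppose $\int_\bX(\alpha-\alpha_0)^{-1/2}dh<\infty$, as happens
when $n\ge2$ and the minima of $\alpha$ are nondegenerate. Then for every
ball $U\subset\Xo$ there is $\beta\in\cinf_c(U)$ such that $\lambda_0$ is an
eigenvalue of $e^{2\beta}g$. There are also metrics with $n=1$ for which
$\lambda_0$ is an eigenvalue.
\end{theorem}

\begin{proof}
(i) Eigenfunctions lie in $\calN$ by Proposition \ref{invert}. For
$u\in\calN$, \eqref{asym} and \eqref{vol} give
$$
\int_{x<x_0}|u|^2dg=\int_\bX\frac{x_0^{2\nu}|a|^2}{2\kappa}\,dh+O(1),
$$
and $\kappa$ is comparable to $\sqrt{\alpha-\alpha_0}$.

(ii) Openness follows from the continuity of $L(\lambda_0)$ in $\bar g$. For
density it suffices to lower $\dim\calN$ by an arbitrarily small
perturbation. Choose a real $u\in\calN\setminus0$. For
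$\beta\in\cinf_c(\Xo)$, the derivative of $V_{s\beta}$ at $s=0$ is
$\dot V=-(\frac{n-1}2\Delta+2\lambda_0)\beta$. If $(\dot Vu,u)=0$ for all
$\beta$, then $(\frac{n-1}2\Delta+2\lambda_0)u^2=0$. This is impossible at a
maximum of $u^2$, and a maximum exists because $u\to0$ at $\bX$. So we can fix
$\beta$ with $(\dot Vu,u)\ne0$.

The proof of Proposition \ref{invert} identifies the cokernel of
$L(\lambda_0)$ with the dual of $\calN$. Let $u_i$ be a basis of $\calN$. By
\eqref{conf} and the Lyapunov--Schmidt reduction, the threshold states of
$e^{2s\beta}g$ correspond to the kernel of a matrix
$s[(\dot Vu_i,u_j)]+O(s^2)$. This matrix is nonzero for small $s\ne0$.

(iii) Take $\beta\in\cinf_c(U)$ equal to $1$ on a smaller ball, and let
$M(s)$ be the number of eigenvalues of $g_s=e^{2s\beta}g$ below $\lambda_0$.
The Dirichlet eigenvalues of the smaller ball scale by $e^{-2s}$, so
$M(s)\to\infty$ as $s\to\infty$. If $g_s$ is nonresonant, then $L(\lambda)$
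is invertible for all nearby $s$ and all $\lambda$ near $\lambda_0$. No
eigenvalue can then be near $\lambda_0$, so $M$ is finite and constant near
$s$. Hence some $g_s$ has a threshold state. Its leading coefficient is
bounded, so it is an eigenfunction by (i).

For $n=1$ take a disc, with $x$, $\bar g$, $\beta$ and $E$ invariant under a
reflection. Let $\alpha$ have a single minimum, nondegenerate and located at
a fixed point $y_0$. Repeat the argument with odd functions. If there is no
odd threshold state, then $L(\lambda_0)$ is bounded below on odd functions.
This is an open condition, and by Proposition \ref{invert}(ii) it excludes
odd eigenfunctions with eigenvalue near $\lambda_0$. So some $g_s$ has an odd
threshold state. Its coefficient vanishes at $y_0$, so
$|a|\le Cd(y,y_0)^\delta$, and the integral in (i) converges.
\end{proof}

Let $p_t(z,z')$ denote the heat kernel.

\begin{theorem}\label{heat}
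Suppose that $g$ is nonresonant and has no eigenvalues. Then
$P(\lambda_0,z,y)>0$, and as $t\to\infty$, locally uniformly in $z,z'$,
$$
p_t(z,z')=\frac{1+o(1)}{\sqrt{4\pi}\;t^{3/2}}
\int_\bX e^{-tq(y)}P(\lambda_0,z,y)P(\lambda_0,z',y)\,dh(y).
$$
\end{theorem}

\begin{proof}
For $\lambda<\lambda_0$ the resolvent preserves positivity, so
$P(\lambda_0,\cdot,y)\ge0$. It is nonzero by Lemma \ref{indep}, and so it is
positive by Harnack's inequality.

Fix a small $\eta>0$. The spectrum above $\lambda_0+\eta$ contributes
$O(e^{-t(\lambda_0+\eta)})$ to $p_t$, locally uniformly. Below
$\lambda_0+\eta$ we use \eqref{density}. Replacing $P(\lambda,\cdot,\cdot)$ by
$P(\lambda_0,\cdot,\cdot)$ causes a relative error $O(\eta^{1/4})$. We then
use
$$
\frac1\pi\int_q^\infty e^{-t\lambda}\sqrt{\lambda-q}\,d\lambda
=\frac{e^{-tq}}{\sqrt{4\pi}\,t^{3/2}} .
$$
The exponentially small errors are negligible, because
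$\int e^{-tq}dh\ge ct^{-n/2}e^{-t\lambda_0}$. Finally let $\eta\to0$.
\end{proof}

Davies \cite{Da} conjectured that on a noncompact manifold
$p_t(z,z')/p_t(z_0,z_0)$ always converges as $t\to\infty$.

\begin{corollary}\label{davies}
Let $g_0$ be the hyperbolic metric on the ball $X$, of any dimension
$n+1\ge2$. There is $\beta\in\cinf(X)$ such that, for all small $s>0$, the
heat kernel of $e^{-2s\beta}g_0$ has a ratio $p_t(z,z_0)/p_t(z_0,z_0)$ with no
limit. The sectional curvatures of these metrics tend uniformly to $-1$ as
$s\to0$.
\end{corollary}

\begin{proof}
For $g_0$ there is a positive radial solution of
$(\Delta-\lambda_0)\varphi=0$ comparable to $x^{n/2}(1+|\log x|)$. If
$u\in\calN$, then $u/\varphi\to0$ at $\bX$, so $u=0$ by the maximum
principle. Thus $L(\lambda)$ is invertible for $g_0$ and all
$\lambda\le\lambda_0$. By continuity, Theorem \ref{heat} applies to
$e^{-2s\beta}g_0$ for any fixed $\beta$ and small $s$. For this metric
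$\alpha=e^{s\beta}$.

Choose $\beta$ so that $\beta|_\bX$ is positive except at two points
$y_1,y_2$, near which it equals
$$
e^{-1/r}\qquad\text{and}\qquad e^{-b(r)/r},\quad
b(r)=2+\sin\log\log(1/r),
$$
respectively. Here $r$ is the $h$-distance to the point for $g_0$. Both
functions are smooth. Let $m_i(t)$ be the integral of
$e^{-t(q-\lambda_0)}dh$ over a small neighborhood of $y_i$, and put
$T=\log t$. On $1/(2T)\le r\le4/T$ we have $b(r)=b(1/T)+o(1)$. Since
$q-\lambda_0$ is comparable to $\beta$, the integrands pass from $1$ to $0$ at
$r=(1+o(1))/T$ and $r=(b(1/T)+o(1))/T$ respectively. They are
$O(\exp(-ce^{T/4}))$ for $r>4/T$. Hence
$$
\mu(t):=m_2(t)/m_1(t)=b(1/T)^n+o(1),
$$
which oscillates between $1$ and $3^n$. With $P_i=P(\lambda_0,\cdot,y_i)$,
Theorem \ref{heat} gives
$$
\frac{p_t(z,z_0)}{p_t(z_0,z_0)}=
\frac{P_1(z)P_1(z_0)+\mu(t)P_2(z)P_2(z_0)}{P_1(z_0)^2+\mu(t)P_2(z_0)^2}+o(1).
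$$
By Lemma \ref{indep} we can choose $z$ with
$P_1(z)/P_1(z_0)\ne P_2(z)/P_2(z_0)$. The fraction is then strictly monotone
in $\mu$, so it does not converge.
\end{proof}

\section{Regularity in the energy}\label{regsec}

Let $I$ be a compact real interval on which $L(\lambda)$ is invertible. The
same is then true near $I$. Let $\nabla$ be the gradient on $(\bX,h)$. For
small $\rho>0$ define
$$
w=\frac{q-\lambda}{\rho^2},\qquad p=\chi(|\nabla q|/\rho),\qquad
\theta=p\,\chi(w),
$$
and
\begin{equation}\label{flat}
\kappa^\rho=(1-\theta)\kappa,\qquad
V^\rho=\chi(x/\rho)(\theta^2-2\theta)(q-\lambda).
\end{equation}
The triple $(g,V^\rho-\lambda,\kappa^\rho/\alpha)$ is admissible. Call its
operator $L^\rho(\lambda)$. The potential $V^\rho$ replaces $q$ by $\lambda$
wherever $q$ is both close to $\lambda$ and nearly stationary.

\begin{proposition}\label{smooth}
Uniformly for $\lambda$ near $I$ we have
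$\norm{L^\rho(\lambda)-L(\lambda)}\le C\rho^{1/2}$, so $L^\rho(\lambda)$ is
invertible for small $\rho$. Let $R^\rho(\lambda)$ be the corresponding
resolvent. For each compact $K\subset\Xo$, each $m$, all small $\rho$, and
$f$ supported in $K$,
$$
\sup_K|\del_\lambda^mR^\rho(\lambda)f|\le C_{m,K}\,\rho^{-2m}\norm f_{C^1}.
$$
\end{proposition}

\begin{proof}
\textit{Step 1.} On the support of $\theta$ we have $|q-\lambda|\le2\rho^2$
and $|\nabla q|\le2\rho$. Hence
\begin{equation}\label{Vest}
|(\rho^2\del_\lambda)^m\del^jV^\rho|\le C_{m,j}\,\rho^{2-j}.
\end{equation}
We also use the following observation. Suppose that $b$ is a function on
$\bX$ with $|b|\le C$ and $|\nabla b|\le C/\rho$, supported where
$|\kappa|\le C\rho$. Then
\begin{equation}\label{bkappa}
\sup|b\kappa|\le C\rho,\qquad \norm{b\kappa}_{C^{1/2}}\le C .
\end{equation}
Indeed, for $y\in\supp b$ and $d=d(y,y')$, the difference of the values of
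$b\kappa$ at $y$ and $y'$ is at most $C\min(1,d/\rho)\rho+Cd^{1/2}$. Taking
$b=\theta$ and interpolating gives
$\norm{\kappa^\rho-\kappa}_{C^\gamma}\le C\rho^{1/2}$. By \eqref{Vest},
$\norm{V^\rho}_{\calH_\gamma}\le C\rho$. The first claim follows from
Lemma \ref{depend}.

\textit{Step 2.} Put $p_1=\chi(4|\nabla q|/\rho)$, and let $\Phi_s$,
$|s|\le1$, be the flow on $X$ of
$$
Z=\rho^2\chi(x/\rho)(1-p_1)\frac{\nabla q}{|\nabla q|^2}.
$$
It preserves $x$ and is the identity for $x\ge2\rho$. Since
$|\del^jZ|\le C_j\rho^{1-j}$, rescaling by $\rho$ shows that
\begin{equation}\label{flow}
|\del_s^m\del^j\Phi_s|\le C_{m,j}\,\rho^{1-j},\qquad m+j\ge1,
\end{equation}
and that $\Phi_s$ is uniformly bi-Lipschitz. Fix $\lambda$, and let $L_s$ be
the operator of the pull-back by $\Phi_s$ of the triple \eqref{flat} at the
energy $\lambda+\rho^2s$. This triple is admissible, and
$L_0=L^\rho(\lambda)$. We claim that all $s$-derivatives of its data are
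bounded, uniformly in $\rho$.

By \eqref{flow}, $|\del_s^m\del^j\Phi_s^*\bar g|\le C\rho^{-j}$. As
$x\le2\rho$ wherever $\Phi_s$ is not the identity, each factor $\rho^{-1}$ is
absorbed when $\del$ is replaced by $x\del$. This handles the coefficients of
the Laplacian. The functions $A$, $B$ and $V^\rho-\lambda$ are simply composed
with $\Phi_s$. By \eqref{Vest} and \eqref{flow}, the $s$-derivatives of the
compositions satisfy $|\del^j(\cdot)|\le C\rho^{1-j}$ for $j\ge1$ and
$x\le2\rho$. So they are bounded in $\calH_\gamma$.

\textit{Step 3.} It remains to treat the indicial root. Differentiation in
$s$ acts on functions of $(\lambda,y)$ as $D=\rho^2\del_\lambda+Z$. It is
enough to show that each $D^m\kappa^\rho$ exists and is bounded in
$C^{1/2}(\bX)$. We have $Dw=-p_1$.

On the open set $\{|\nabla q|>\rho/2\}$ we get $Dw=0$. There $\kappa$ is
constant along the flow lines of $D$, and $D\kappa^\rho=-(Dp)\chi(w)\kappa$.
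On the open set $\{|\nabla q|<\rho\}$ we have $\kappa^\rho=\rho\,G(w)$, where
$G(w)=(1-\chi(w))\sqrt w$. This $G$ is smooth, and its derivatives of positive
order are bounded. The two sets cover $\bX$, and $Dp$ and $p_1$ have disjoint
supports. So for $m\ge1$,
$$
D^m\kappa^\rho=-(D^mp)\chi(w)\kappa-\rho\,D^{m-1}\bigl(p_1G'(w)\bigr).
$$
The first term is bounded in $C^{1/2}$ by \eqref{bkappa}. The second is a sum
of terms $\rho\,b\,G^{(j)}(w)$ with $j\ge1$, $|b|\le C$ and
$|\nabla b|\le C/\rho$. Here $b$ is supported in $\{|\nabla q|\le\rho\}$,
where $|\nabla w|\le1/\rho$. So the second term is uniformly Lipschitz. This
proves the claim.

\textit{Step 4.} By Lemma \ref{depend}, $L_s$ is smooth in $s$ with uniformly
bounded derivatives. Therefore $L_s^{-1}$ exists for $|s|\le c$ and has the
same property. For small $\rho$ the flow is the identity near $K$. The
function $\Phi_s^*R^\rho(\lambda+\rho^2s)f$ lies in the outgoing space of the
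pulled-back triple, and it solves the pulled-back equation with right side
$f$. So it equals $x^{\sigma_s}L_s^{-1}(x^{-\sigma_s}f)$, where $\sigma_s$ is
the exponent of that triple. On $K$ it also equals $R^\rho(\lambda+\rho^2s)f$.
Differentiating at $s=0$ gives the estimate.
\end{proof}

If $I$ contains no critical value of $q$, then $\theta=0$ for small $\rho$.
This gives the following.

\begin{corollary}\label{cinfty}
For $f\in\cinf_c(\Xo)$, the function $R(\lambda+i0)f$ is smooth in
$\lambda>\lambda_0$ outside the set of critical values of $q$.
\end{corollary}

\section{Late-time tails}\label{tailsec}

Write
$$
P_y(z)=P(q(y),z,y)
$$
for the Poisson kernel with pole $y$, taken at the threshold belonging to
$y$. In this section $I$ is a compact interval that contains no eigenvalue.
If $\lambda_0\in I$ we assume that $g$ is nonresonant. Let
$\phi\in\cinf_c(\bbR)$ be supported in $I$, and let $\omega$ be a real smooth
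function near $I$ with $\omega'>0$. The Schr\"odinger and wave groups
correspond to $\omega(\lambda)=\lambda$ and $\omega(\lambda)=\sqrt\lambda$.

\begin{theorem}\label{tails}
Fix $0<\epsilon\le1/20$. Put $\rho=t^{-1/2+\epsilon}$, and let $m(t)$ be the
volume of $\{|\nabla q|\le2\rho\}\subset\bX$. As $t\to+\infty$, the kernel of
$e^{-it\omega(\Delta)}\phi(\Delta)$ equals
$$
\frac1{\sqrt{4\pi}}\int_\bX\chi\Bigl(\frac{|\nabla q|}\rho\Bigr)
\frac{e^{-it\omega(q)}\phi(q)}{(it\omega'(q))^{3/2}}\,P_y(z)P_y(z')\,dh(y)
+O\bigl(t^{-\frac74+4\epsilon}m(t)\bigr)
$$
in $\cinf(\Xo\times\Xo)$.
\end{theorem}

In particular the kernel is always $O(t^{-3/2})$, and it is $o(t^{-3/2})$ if
the critical set of $\alpha$ has measure zero.

\begin{proof}
Let $f,f'$ be real, supported in a fixed compact set, with $C^1$ norms at
most $1$. Put $F(\lambda)=(R(\lambda)f,f')$. By Stone's formula,
\begin{equation}\label{stone}
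\bigl(e^{-it\omega(\Delta)}\phi(\Delta)f,f'\bigr)=
\frac1{2\pi i}\int e^{-it\omega(\lambda)}\phi(\lambda)
\bigl(F(\lambda)-\overline{F(\lambda)}\bigr)\,d\lambda .
\end{equation}
Apply Lemma \ref{compare} to the triple \eqref{flat}, with $\tau=C\rho^2$ and
$$
S=S_\lambda=\{|\nabla q|\le2\rho,\ |q-\lambda|\le2\rho^2\}.
$$
On $S_\lambda$ we have $|\kappa|\le C\rho$, so
$\rho^{\nu+\nu'}=1+O(\rho\log\rho)$. By Proposition \ref{smooth} and
\eqref{holder}, $a'_{f'}(y)$ differs from $(P_y,f')$ by $O(\rho^{1/2})$ there.
Likewise $a_f(\lambda,y)$ differs from $(P_y,f)$ by $O(\rho^{1/2})$. Hence
\begin{equation}\label{split}
F(\lambda)=(R^\rho(\lambda)f',f)-\int_\bX\theta\kappa\,(P_y,f)(P_y,f')\,dh
+O(\rho^{3/2}|S_\lambda|).
\end{equation}

Insert \eqref{split} and its conjugate into \eqref{stone}. By Proposition
\ref{smooth} and integration by parts, the first term contributes
$O((t\rho^2)^{-k})$ for every $k$. This is $O(t^{-\infty})$, since
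$t\rho^2=t^{2\epsilon}$. Because $\int|S_\lambda|\,d\lambda\le4\rho^2m(t)$,
the last term contributes $O(\rho^{7/2}m(t))$.

In the middle term we integrate first in $s=\lambda-q(y)$, where
$|s|\le2\rho^2$. We have
$$
e^{-it\omega(\lambda)}\phi(\lambda)=
e^{-it\omega(q)}\phi(q)\,e^{-it\omega'(q)s}+O(\rho^2+t\rho^4).
$$
As $t\rho^4\le\rho^{1/2}$, this error also contributes $O(\rho^{7/2}m(t))$.
Next, $-\kappa=i(s+i0)^{1/2}$ and $-\bar\kappa=-i(s-i0)^{1/2}$. For $\xi>0$,
$$
\int e^{-i\xi s}(s+i0)^{1/2}ds=\sqrt\pi\,(i\xi)^{-3/2},\qquad
\int e^{-i\xi s}(s-i0)^{1/2}ds=0 .
$$
We use these with $\xi=t\omega'(q)$. Inserting the cutoff $\chi(s/\rho^2)$
changes them by $O(\rho^3(\xi\rho^2)^{-k})$ for every $k$. This produces the
stated main term. Since $q$ has a critical point, $m(t)\ge c\rho^n$, and all
errors are $O(t^{-7/4+4\epsilon}m(t))$.

We have bounded the remainder kernel in a negative Sobolev norm. Applying
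$\Delta$ to it in either variable just replaces $\phi$ by $\lambda\phi$,
because $\Delta P_y=q(y)P_y$. Elliptic regularity then gives the bound in
$\cinf$.
\end{proof}

To remove the frequency cutoff we need the following high-energy condition.
\begin{itemize}
\item[(H)] For $\psi\in\cinf_c(\Xo)$ and each $m$, the norm of
$\del_\lambda^m\,\psi R(\lambda+i0)\psi$ on $L^2$ grows at most polynomially
as $\lambda\to+\infty$.
\end{itemize}
For non-trapping metrics, S\'a Barreto--Wang \cite{SW} show that at high
energies the cut-off resolvent is holomorphic and polynomially bounded in a
strip about the real axis, in the variable $\sqrt\lambda$. By Cauchy's
inequalities these metrics satisfy (H).

\begin{corollary}\label{morse}
Let $\alpha$ be a Morse function, and take Hessians with respect to $h$.

{\rm(i)} The kernel of $e^{-it\omega(\Delta)}\phi(\Delta)$ equals
$$
\frac{(2\pi)^{n/2}}{\sqrt{4\pi}}\sum_{d\alpha(y)=0}
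\frac{e^{-i\pi(3+\sgn q''(y))/4}\;e^{-it\omega(q(y))}\,\phi(q(y))}
{|\det q''(y)|^{1/2}\,\bigl(t\omega'(q(y))\bigr)^{(n+3)/2}}\,P_y(z)P_y(z')
$$
up to an error $O(t^{-\frac{n+3}2-\frac1{12}})$ in $\cinf(\Xo\times\Xo)$.

{\rm(ii)} Suppose that $g$ is nonresonant and satisfies {\rm(H)}. Let
$f\in\cinf_c(\Xo)$ be real, and let $u_c(t)$ be the projection of
$\Delta^{-1/2}\sin(t\sqrt\Delta)f$ onto the continuous spectral subspace.
Then, in $\cinf(\Xo)$,
$$
u_c(t)=t^{-\frac{n+3}2}\sum_{d\alpha(y)=0}
\re\bigl[C_y\,e^{-in\alpha(y)t/2}\,(P_y,f)\,P_y\bigr]
+O\bigl(t^{-\frac{n+3}2-\frac1{12}}\bigr),
$$
where
$$
C_y=\Bigl(\frac{n\alpha(y)}\pi\Bigr)^{1/2}\Bigl(\frac{4\pi}n\Bigr)^{n/2}
\frac{e^{-i\pi(1+\sgn\alpha''(y))/4}}{|\det\alpha''(y)|^{1/2}} .
$$
If some $(P_y,f)\ne0$, then $u_c$ is not $o(t^{-(n+3)/2})$ on any open set.
\end{corollary}

\begin{proof}
(i) The integral in Theorem \ref{tails} now lives on balls of radius
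$O(\rho)$ about the critical points, and $m(t)\le C\rho^n$. On each ball we
freeze the amplitude at the center. By \eqref{holder} the resulting error is
$O(t^{-3/2}\rho^{n+1/5})$. The cutoff $\chi(|\nabla q|/\rho)$ may then be
replaced by a fixed one at a cost $O(t^{-\infty})$, since each integration by
parts gains $(t\rho^2)^{-1}$. Stationary phase gives the formula, with total
error $O(t^{-(n+3)/2-1/10+(n+4)\epsilon})$. Take $\epsilon$ small.

(ii) Choose a real $\phi_0\in\cinf_c((0,\infty))$ equal to $1$ near
$[\lambda_0,\max q]$ and to $0$ near the eigenvalues. Apply (i) with
$\omega=\sqrt\lambda$ and $\phi=\lambda^{-1/2}\phi_0$, and take minus the
imaginary part. On the rest of the continuous spectrum the density
$e(\lambda)f$ is smooth, by Corollary \ref{cinfty}. Its derivatives decay
rapidly, by (H) and the identity $e(\lambda)f=\lambda^{-k}e(\lambda)\Delta^kf$.
So this part is $O(t^{-\infty})$. Finally, terms with different frequencies
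cannot cancel, and by Lemma \ref{indep} neither can terms with the same
frequency.
\end{proof}

\section{Continuation through the irregular spectrum}\label{contsec}

\begin{theorem}\label{analytic}
Let $\lambda>\lambda_0$ be a regular value of $q$. Suppose that $X$, $x$ and
$\bar g$ are real-analytic in a neighborhood of $\{q=\lambda\}\subset\bX$.
Then for each compact $K\subset\Xo$ the resolvent, as a map from $C^1$
functions supported in $K$ to $C(K)$, continues holomorphically from the
upper half-plane to a neighborhood of $\lambda$.
\end{theorem}

\begin{proof}
Use a collar that is analytic near $\{q=\lambda\}$, where the vector field
$Y=\nabla q/|\nabla q|^2$ is also analytic. Let $\psi\in\cinf(X)$ equal $1$
near this set and be supported in a small neighborhood of it, away from $K$.
For small real $\mu$,
$$
\Psi_\mu(x,y)=\bigl(x,\ \exp(\mu\psi(x,y)Y)\,y\bigr)
$$
is a diffeomorphism of $X$ preserving $x$. Let $L_\mu$ be the operator of the
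pull-back by $\Psi_\mu$ of the triple defining $L(\lambda+\mu)$.

By analyticity, the pull-backs of $\bar g$, $A$, $B$ and $\alpha$ extend
holomorphically to small complex $\mu$, with values in $\cinf$. On the
boundary $q\circ\Psi_\mu=q+\mu\psi$. So the pull-back of
$\kappa(\lambda+\mu,\cdot)$ is
$$
\kappa(\lambda,\cdot)\Bigl(1-\mu\,\frac{1-\psi}{q-\lambda}\Bigr)^{1/2},
$$
which is holomorphic in $\mu$ with values in $C^{1/2}(\bX)$. The relation
$c_0|_\bX=0$ persists for complex $\mu$ by the identity theorem. Formula
\eqref{Lform} therefore defines a holomorphic family $L_\mu$, which is
invertible at $\mu=0$. As in Step 4 of the proof of Proposition \ref{smooth},
$R(\lambda+\mu+i0)f=x^{\sigma_\mu}L_\mu^{-1}(x^{-\sigma_\mu}f)$ on $K$ for
real $\mu$. The boundary value of the resolvent is thus real-analytic, and
the theorem follows.
\end{proof}

By Corollary \ref{morse}(i) and Lemma \ref{indep}, when $\alpha$ is a Morse
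function the resolvent is not smooth at any critical value above $\lambda_0$.
So for an analytic metric with Morse $\alpha$, continuation across
$(\lambda_0,\infty)$ fails exactly at the critical values. For smooth metrics
the situation is very different.

\begin{theorem}\label{natural}
There is a residual set of conformally compact metrics on $X$ with the
following property. For any nonempty open $U\subset\Xo$, the resolvent kernel
on $U\times U$ has no meromorphic continuation from the upper half-plane to a
neighborhood of any point of $q(\bX)$.
\end{theorem}

\begin{proof}
For real $f\in\cinf_c(\Xo)$ put $F_g(\lambda)=(R(\lambda)f,f)$. Let $J$ be a
bounded open interval and $M\in\mathbb N$. Define $\calB(f,J,M)$ to be the set
of metrics for which $F_g$ continues holomorphically to the disc with
diameter $J$, with $|F_g|\le M$ there. This set is closed, by Montel's
theorem. Define $\calU(f,J)$ to be the set of metrics for which
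$\bar J\subset(\lambda_0,\infty)$ and there is $y_*\in\bX$ with
$$
\lambda_*:=q(y_*)\in J,\qquad dq(y_*)\ne0,\qquad a_f(\lambda_*,y_*)\ne0 .
$$
This set is open. We claim that $\calU\cap\calB$ has no interior point, and
so is nowhere dense.

Suppose that $g$ is an interior point. Then for some $k\ge2$ we have
$e^{2\beta}g\in\calB$ whenever $\norm\beta_{C^k}$ is small. Fix a smooth
$b\ge0$ on $\bX$, with $b(y_*)>0$, supported so close to $y_*$ that $dq\ne0$
and $\re[a_f(\lambda_*,y)^2/a_f(\lambda_*,y_*)^2]\ge1/2$ on its support. Fix a
nonzero $\eta\in\cinf_c((1,2))$ with $\eta\ge0$. For small $\rho$ put
$$
\beta=\tau\,\chi(x/\rho)\,b(y)\,\eta\Bigl(\frac{q(y)-\lambda_*}\rho\Bigr),
\qquad\tau=\rho^{k+2},\qquad \Theta=F_{e^{2\beta}g}-F_g .
$$
Then $\norm\beta_{C^k}\to0$, and $\beta=0$ on $\supp f$.

By \eqref{conf}, $F_{e^{2\beta}g}=(R'f,f)$, where $R'$ belongs to the
potential $V_\beta$ and to $\kappa'=\sqrt{q-\lambda e^{2\beta}}$. As
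$\rho\to0$ we have $V_\beta\to0$ in $\calH_\gamma$ and $\kappa'\to\kappa$ in
$C^\gamma$. So $L'\to L(\lambda)$ and $a'_f\to a_f$, uniformly for
$\lambda\in\bar J$. Lemma \ref{compare} applies, with $C\tau$ in place of
$\tau$, to the set $S=\supp\beta|_\bX$, whose volume is $O(\rho)$. It gives
\begin{equation}\label{Theta}
\Theta(\lambda)=\int_S(\kappa-\kappa')\rho^{\nu+\nu'}a_fa'_f\,dh+O(\tau\rho).
\end{equation}
Both $\kappa$ and $\kappa'$ lie in the closed fourth quadrant. Hence
$|\kappa-\kappa'|\le|\kappa^2-\kappa'^2|/|\kappa|\le C\tau|q-\lambda|^{-1/2}$.
Using $q$ as a coordinate on $S$, we obtain
\begin{equation}\label{upper}
|\Theta(\lambda)|\le C\tau\rho\,(\rho+|\lambda-\lambda_*|)^{-1/2},\qquad
\lambda\in\bar J .
\end{equation}
At $\lambda=\lambda_*$, both $\kappa$ and $\kappa'$ are real and comparable to
$\rho^{1/2}$ on $S$. So $\kappa-\kappa'\ge c\beta\rho^{-1/2}$ and
$\rho^{\nu+\nu'}\to1$. By the choice of $b$, \eqref{Theta} gives
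$|\Theta(\lambda_*)|\ge c\tau\rho^{1/2}$. On the other hand
$|\Theta(\lambda_*+\rho^{1/2})|\le C\tau\rho^{3/4}$ by \eqref{upper}.
Therefore $|\Theta'|\ge c\tau$ somewhere in
$[\lambda_*,\lambda_*+\rho^{1/2}]$.

But $\Theta$ is holomorphic and bounded by $2M$ on a fixed disc. Each of its
derivatives is thus bounded near $\lambda_*$, uniformly in $\rho$.
Interpolating between the $m$-th derivative and the bound
$|\Theta|\le C\tau\rho^{1/2}$ gives
$|\Theta'|\le C_m(\tau\rho^{1/2})^{1-1/m}$ near $\lambda_*$. For $m>2k+5$ this
is $o(\tau)$. The contradiction proves the claim.

Choose a countable family of real test functions such that, for each open
$U$, those supported in $U$ are dense in the real-valued functions of
$\cinf_c(U)$. Consider the metrics for which $\alpha$ is a Morse function and
which avoid all the sets $\calU(f,J)\cap\calB(f,J,M)$, with $f$ in the family
and $J$ rational. They form a residual set. Suppose that for one of them the
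kernel on $U\times U$ continues meromorphically near a point of $q(\bX)$.
Since $q$ is a Morse function, the region of continuation contains a regular
value $\lambda_*=q(y_*)>\lambda_0$. By Lemma \ref{indep}, some $f$ in the
family, supported in $U$, has $a_f(\lambda_*,y_*)\ne0$. The function $F_g$ is
continuous up to $\lambda_*$, so it has no pole there. Hence
$g\in\calU(f,J)\cap\calB(f,J,M)$ for a short rational interval $J$ and some
$M$, contrary to the choice of $g$.
\end{proof}

\end{document}
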